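\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{lemma*}{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\newtheorem{rems}[thm]{Remarks}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathcal H}
\newcommand{\db}{\bar\partial}
\newcommand{\g}{\mathfrak g}
\newcommand{\p}{\mathfrak p}
\newcommand{\aaa}{\mathfrak a}
\newcommand{\lev}{\mathcal L}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Alb}{\operatorname{Alb}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

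\title[TWISTED $L^2$ ESTIMATES AND LARGE FUNDAMENTAL GROUPS]
{TWISTED $L^2$ ESTIMATES AND THE HOLOMORPHIC EULER CHARACTERISTIC
OF VARIETIES WITH LARGE FUNDAMENTAL GROUP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper combines the $L^2$ index theorem with a magnetic twist of the
$\db$ operator on the universal cover, in order to study Koll\'ar's
conjecture that a variety of general type with large fundamental group
satisfies $\chi(X,K_X)>0$. We prove the conjecture for all smooth
projective varieties which carry a large linear representation with
discrete image, and in particular for aspherical varieties whose
fundamental group is linear over $\Z$. No semisimplicity is assumed. For
these varieties, being of general type is equivalent to the existence of
a nonzero $L^2$ holomorphic form of top degree on the universal cover.
The main analytic point is that the twist can be removed {\em without a
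spectral gap}.
\end{abstract}

\maketitle

\section*{Introduction}

This paper is concerned with the existence of square integrable
holomorphic forms on the universal cover $M$ of a smooth complex
projective variety $X$ of dimension $n$. A representation $\rho$ of
$\pi_1X$ is called {\em large} if $\rho(\pi_1C)$ is infinite for every
nonconstant map from a smooth compact curve $C$ to $X$. The group
$\pi_1X$ is called large if the identity map has this property. This is
the case when $X$ is aspherical, since a contractible K\"ahler manifold
contains no compact curve.

Gromov \cite{Gr} proved that $\chi(X,K_X)>0$ when $X$ is K\"ahler
hyperbolic, by twisting with a line bundle of small curvature on $M$ and
applying an $L^2$ index theorem for the resulting projective action.
Koll\'ar \cite[Ch.~18]{Ko} conjectured that the same inequality holds
whenever $X$ is of general type and $\pi_1X$ is {\em generically} large,
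that is, large on the subvarieties through a very general point. In this
generality the conjecture was disproved by Ein and Lazarsfeld \cite{EL}.
Their example is a resolution of a quotient of a product of three curves.
It contains rational curves, so it does not decide the conjecture for
large fundamental groups, or for aspherical varieties.

We call a group {\em solvable-by-discrete} if it admits a homomorphism to
some $\GL_m(\C)$ with discrete image and virtually solvable kernel.
Discrete linear groups, such as subgroups of $\GL_N(\Z)$, are examples,
and so are solvable groups. Our main result is the following.

\begin{thm*}
Let $X$ be a smooth projective variety of dimension $n$ which has a large
representation $\rho:\pi_1X\to\GL_N(\C)$ with solvable-by-discrete image.
Then the following are equivalent:
\begin{itemize}
\item[(a)] $X$ is of general type;
\item[(b)] $\chi(X,K_X)>0$;
\item[(c)] $M$ carries a nonzero $L^2$ holomorphic $n$-form.
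\end{itemize}
\end{thm*}

What is new is that (a) implies (b) and (c). The closest earlier result
is that of Deng and Wang \cite{DW}, see also \cite{Deng}. For any
generically large linear representation, they proved that
$\chi(X,K_X)\ge0$, that (b) and (c) are equivalent, and that these imply
(a). The inequality $\chi(X,K_X)\geq 0$ had been obtained by Green and
Lazarsfeld \cite{GL1} for varieties of maximal Albanese dimension, and by
Jost and Zuo \cite{JZ} and Cao and Xavier \cite{CX} when the K\"ahler form
has a primitive of linear growth on $M$. The strict inequality was known
in dimension at most three \cite{Mi}, when the Albanese map is generically
finite with image not fibred by tori \cite{EL}, and in the hyperbolic
situations of \cite{Gr} and of Eyssidieux's work on variations of pure
Hodge structure \cite{Ey}.

The difficulty in general is that the solvable radical of the monodromy
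produces flat directions. Zero may then lie in the spectrum of the
Laplacian outside the middle degree, so that Gromov's argument does not
apply. We treat the two kinds of directions separately. Hyperbolic
directions are handled by a twist. The hypothesis that $X$ is of general
type is used only in the flat directions, through the theorem of Popa and
Schnell \cite{PS} on zeros of holomorphic one-forms.

Section 1 fixes the notation and puts $\rho$ in a convenient form. In
section 2 we prove an extension theorem, which produces an $L^2$
holomorphic $n$-form on $M$ from an $L^2$ holomorphic form of top degree
on one fibre. We twist $\db$ by a magnetic field $t\,i\partial\db b$,
where $b$ is a Lipschitz plurisubharmonic function which is constant
along the fibres. For large $t$, twisted holomorphic forms exist by the
Ohsawa--Takegoshi theorem. We show that passing from $t$ to $s<t$ changes
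such a form by a relative amount $O((t-s)/\sqrt s)$. Since $s^{-1/2}$ is
integrable at zero, the form survives when the field is switched off.

In section 3 we construct the fibres and the function $b$ from the
harmonic map attached to the semisimple part of $\rho$. The fibres are
those of Mok's factorization theorem \cite{Mo}, and $b$ comes from a
Busemann function. In section 4 we show that the covers of the fibres
induced by $M$ have no $L^2$ holomorphic forms below the top degree. This
follows the method of \cite{JZ}, \cite{CX} and \cite{DW}. We give the
proofs because these covers need not be universal. In section 5 we treat
varieties with finite Albanese map, prove the main theorem by induction
on the dimension, and give some consequences.

Our method does not settle the conjecture for arbitrary large fundamental
groups, nor for linear groups that are not solvable-by-discrete. The
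places where the hypotheses enter are listed at the end of section 5.

\section{Preliminaries}

Varieties are complex and connected. We fix a K\"ahler form $\omega$ on
$X$ and use the induced metrics on subvarieties and their covers. These
metrics are complete. If $Y\subset X$ is a smooth closed subvariety, then
$\widehat Y$ denotes a connected component of its preimage in $M$. It is
a Galois cover of $Y$, whose group $\Lambda$ is the image of $\pi_1Y$ in
$\pi_1X$. We write $\HH^p(\widehat Y)$ for the space of $L^2$ holomorphic
$p$-forms on $\widehat Y$. Such forms are harmonic, hence closed and
coclosed. Atiyah's $L^2$ index theorem \cite{At} and Hodge symmetry give,
for $m=\dim Y$,
\begin{equation}\label{atiyah}
\chi(Y,K_Y)=\sum_{p=0}^m(-1)^{m-p}\dim_\Lambda\HH^p(\widehat Y).
\end{equation}
The von Neumann dimension $\dim_\Lambda$ of a nonzero space is positive.

The Levi form of a real function $\varphi$ is
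$\lev_\varphi(v)=\sum\varphi_{j\bar k}v^j\bar v^k$. A {\em tube} of
codimension $k$ in a projective manifold is an open set $U$ together with
a proper holomorphic submersion $g:U\to\D^k$ onto the unit polydisc, with
connected fibres. Its {\em central fibre} is $F=g^{-1}(0)$. Since $U$ is
diffeomorphic to $F\times\D^k$, every component $\widehat U$ of its
preimage in a covering is diffeomorphic to $\widehat F\times\D^k$. We
also write $g$ for the projection $\widehat U\to\D^k$.

The hypothesis of the main theorem is inherited by smooth closed
subvarieties and by finite \'etale covers. Each of the conditions (a),
(b), (c) is unchanged by passing to a finite \'etale cover. We denote by
$\rho^{ss}$ the semisimplification of $\rho$.

\begin{lemma}\label{normal}
Let $\rho:\pi_1X\to\GL_N(\C)$ have solvable-by-discrete image. After
replacing $X$ by a finite \'etale cover, there are a connected semisimple
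Lie group $G$, with trivial centre and no compact factors, and a
homomorphism $\sigma:\pi_1X\to G$, with the following properties.
\begin{itemize}
\item[(1)] The image of $\sigma$ is discrete, torsion free and Zariski
dense, and $\rho(\ker\sigma)$ is virtually solvable. In particular,
$G\neq1$ if $\rho(\pi_1X)$ is not virtually solvable.
\item[(2)] Let $Z\to X$ be a map from a smooth projective variety. If
$\sigma$ is trivial on $\pi_1Z$ and $Z\to\Alb X$ is constant, then
$\rho^{ss}$ is trivial on $\pi_1Z$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Gamma'$ be a discrete linear quotient of $\rho(\pi_1X)$ with
virtually solvable kernel. We may assume that $\Gamma'$ lies in the
identity component $H$ of its real Zariski closure. Let $R$ be the
radical of $H$. By Auslander's theorem \cite[8.24]{Ra}, the closure of
the image of $\Gamma'$ in $H/R$ has solvable identity component. Its Lie
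algebra is an ideal by Zariski density, so it is zero, and the image is
discrete. Let $G$ be the quotient of $H/R$ by its finite centre and its
compact factors. The image of $\Gamma'$ in $G$ is still discrete and
Zariski dense. The kernel of $\Gamma'\to G$ is a discrete subgroup of an
amenable Lie group. Hence $\rho(\ker\sigma)$ contains no nonabelian free
group, and it is virtually solvable by the Tits alternative. By Selberg's
lemma, we may assume that the images of $\sigma$ and $\rho^{ss}$ are
torsion free. We may also assume that the complex Zariski closure $L$ of
the image of $\rho^{ss}$ is connected.

The group $L$ is reductive, and the Zariski closure of
$\rho^{ss}(\ker\sigma)$ is a virtually solvable normal subgroup of it.
This subgroup is therefore central. In (2), the group
$\rho^{ss}(\pi_1Z)$ thus lies in the centre of $L$. Its image in
$L/[L,L]$ is finite, because $H_1(Z,\Q)\to H_1(X,\Q)$ is zero. As the
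centre meets $[L,L]$ in a finite group, $\rho^{ss}(\pi_1Z)$ is finite,
hence trivial.
\end{proof}

\section{A twisted extension theorem}

In this section $X$ is any smooth projective variety. We fix a Hermitian
holomorphic vector bundle $E$ on $X$ and a holomorphic bundle map
$\theta:T_X\to E$, whose rank need not be constant. The letter $C$
denotes constants which may change from line to line.

\begin{defn*}
A {\em horizontal potential} for $\theta$ is a smooth plurisubharmonic
function $b$ on $M$ for which there are constants $C,c,r,R>0$ such that
\begin{itemize}
\item[(P1)] $|\partial b(v)|\le C|\theta(v)|$ for all $v\in T_M$;
\item[(P2)] every ball of radius $R$ in $M$ contains a ball of radius $r$
on which $\lev_b(v)\ge c|\theta(v)|^2$ for all $v$.
\end{itemize}
\end{defn*}

By (P1), $b$ is Lipschitz. No positivity is required along $\ker\theta$.

\subsection{The twisted operator}
For a smooth real function $\varphi$ on $M$, put
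$\|u\|^2_\varphi=\int_M|u|^2e^{-\varphi}$. Multiplication by $e^{-tb/2}$
identifies the $L^2$ space with weight $tb$ with the unweighted one. It
transforms $\db$ into the $(0,1)$ part of the unitary connection
\[
\nabla_t=d+\tfrac t2(\db b-\partial b),\qquad \nabla_t^2=t\,\partial\db b .
\]
Thus weighted holomorphic forms are the zero modes of a magnetic $\db$
operator with bounded vector potential. We compute in the weighted
picture.

The metric identifies an $(n,1)$-form $w$ with a section $W$ of
$T_M\otimes K_M$. For smooth compactly supported $w$, the
Bochner--Kodaira formula, cf.\ \cite{Siu}, reads
\begin{equation}\label{BK}
Q_\varphi(w):=\|\db w\|_\varphi^2+\|\db^*_\varphi w\|_\varphi^2
=\|\db W\|_\varphi^2+\int_M\lev_\varphi(W)\,e^{-\varphi}.
\end{equation}
There is no Ricci term, since it cancels against the curvature of $K_M$.
We also note that, for a real function $f$ and an $(n,0)$-form $u$, one
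has pointwise
\begin{equation}\label{pair}
|\langle\db f\wedge u,w\rangle|\le |u|\,|\partial f(W)|.
\end{equation}

\begin{lemma}\label{coercive}
Let $b$ be a horizontal potential and let $T>0$. There is a constant $C$
such that
\[
s\,\|\theta W\|_{sb}^2\le C\,Q_{sb}(w)
\]
for all $0<s\le T$ and all smooth compactly supported $(n,1)$-forms $w$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the union of the balls of radius $r$ in (P2). We apply
Lemma B of the appendix to the section $\theta W$ of $E\otimes K_M$.
Since $\theta$ is holomorphic and bounded, $|\db(\theta W)|\le C|\db W|$.
Hence
\[
\|\theta W\|^2_{sb}\le C\Big(\|\db W\|_{sb}^2+\int_\Omega|\theta W|^2e^{-sb}\Big)
\le C\Big(\|\db W\|_{sb}^2+\frac1c\int_M\lev_b(W)e^{-sb}\Big).
\]
Now multiply by $s$ and use \eqref{BK}.
\end{proof}

\subsection{Removing the twist}
Lemma \ref{coercive} controls only $\theta W$, so it gives no spectral
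gap. By (P1) and \eqref{pair}, however, this is the only component that
matters when the strength of the field is changed. Solving $\db$ after a
change of weight is an idea familiar from \cite{DF} and \cite{BC}. Here
we iterate it infinitely often.

\begin{prop}\label{untwist}
Let $b$ be a horizontal potential. Suppose that for some $T>0$ there is a
nonzero holomorphic $n$-form $\alpha$ on $M$ with
$\|\alpha\|_{Tb}<\infty$. Then $\HH^n(M)\ne0$.
\end{prop}

\begin{proof}
Let $0<s<t\le T$, and let $\alpha_t$ be a holomorphic $n$-form with
$\|\alpha_t\|_{tb}<\infty$. Put $\alpha'=e^{(s-t)b/2}\alpha_t$. Then
\[
\|\alpha'\|_{sb}=\|\alpha_t\|_{tb},\qquad
\db\alpha'=\tfrac{s-t}2\,\db b\wedge\alpha'.
\]
By \eqref{pair}, (P1) and Lemma \ref{coercive},
\[
|\langle\db\alpha',w\rangle_{sb}|^2
\le C(t-s)^2\|\alpha_t\|_{tb}^2\,\|\theta W\|_{sb}^2
\le C_1^2\,\frac{(t-s)^2}{s}\,\|\alpha_t\|_{tb}^2\,Q_{sb}(w),
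\]
where $C_1$ does not depend on $s$, $t$ or $\alpha_t$. By Lemma A of the
appendix, there is a holomorphic $n$-form $\alpha_s$ with
$\|\alpha_s-\alpha'\|_{sb}\le C_1(t-s)s^{-1/2}\|\alpha_t\|_{tb}$. In terms
of the forms $u_t=e^{-tb/2}\alpha_t$ and the unweighted norm, this says
\begin{equation}\label{step}
\|u_s-u_t\|\le C_1\frac{t-s}{\sqrt s}\,\|u_t\|.
\end{equation}

Set $t_j=Tq^j$, where $q<1$ is so close to $1$ that the numbers
\[
\epsilon_j=C_1\frac{t_j-t_{j+1}}{\sqrt{t_{j+1}}}
=C_1\sqrt T\,(1-q)\,q^{(j-1)/2},\qquad j\ge0,
\]
are all less than $1$. Starting from $\alpha_T=\alpha$, we apply
\eqref{step} successively. Since $\sum\epsilon_j<\infty$, the forms
$u_{t_j}$ converge in $L^2$ to a form $u$, and
\[
\|u\|\ge\|u_T\|\prod_j(1-\epsilon_j)>0 .
\]
The holomorphic forms $\alpha_{t_j}=e^{t_jb/2}u_{t_j}$ converge to $u$
locally in $L^2$. Hence $u$ is holomorphic.
\end{proof}

\subsection{Extension from a fibre}
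We use the Ohsawa--Takegoshi theorem in the following form \cite{Oh}. Let
$f$ be a bounded holomorphic function on a Stein manifold, with $df\ne0$
along $\{f=0\}$. Then every $L^2$ holomorphic form $\gamma$ of top degree
on $\{f=0\}$ extends, in the sense that there is an $L^2$ holomorphic
form of top degree on the manifold which equals $df\wedge\gamma$ along
$\{f=0\}$.

\begin{thm}[Extension theorem]\label{extension}
Let $b$ be a horizontal potential, and let $(U,g)$ be a tube in $X$ of
codimension $k\ge1$ with central fibre $F$. Suppose that on some
component $\widehat U\subset M$ one has $b=b_0\circ g$, with $b_0$
strictly plurisubharmonic on $\D^k$. If $\HH^{n-k}(\widehat F)\ne0$, then
$\HH^n(M)\ne0$.
\end{thm}

\begin{proof}
Choose an ample divisor $A$ on $X$ which does not contain $F$. The graph
of $g$ embeds $U\setminus A$ as a closed submanifold of
$(X\setminus A)\times\D^k$. So $U\setminus A$ is Stein, and so is any
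covering of it. We apply the Ohsawa--Takegoshi theorem $k$ times, to the
components of $g$. Since $L^2$ holomorphic $n$-forms extend across
divisors, we obtain an $L^2$ holomorphic $n$-form $\alpha_0$ on
$\widehat U$ which does not vanish identically along $\widehat F$.

Let $\kappa\in C_c^\infty(\D^k)$ satisfy $0\le\kappa\le1$ and $\kappa=1$
near $0$. We regard $\kappa$ as a function on $\widehat U$, extended by
zero to $M$. For $0<\epsilon\le1$ put
\[
\psi_\epsilon=k\,\kappa\log(|g|^2+\epsilon),\qquad
\varphi_\epsilon=Tb+\psi_\epsilon .
\]
The functions $\psi_\epsilon$ are smooth and uniformly bounded above, and
$\lev_{\psi_\epsilon}(v)\ge-C|dg(v)|^2$ on $\supp\kappa$, uniformly in
$\epsilon$. We can therefore fix $T$ so large that every
$\varphi_\epsilon$ is plurisubharmonic on $M$, with
$\lev_{\varphi_\epsilon}(v)\ge|dg(v)|^2$ on $\supp\kappa$. On
$\supp d\kappa$ the functions $\varphi_\epsilon$ are uniformly bounded.
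By \eqref{pair} and \eqref{BK},
\[
|\langle\db\kappa\wedge\alpha_0,w\rangle_{\varphi_\epsilon}|^2
\le C\int_{\supp\kappa}|dg(W)|^2e^{-\varphi_\epsilon}
\le C\,Q_{\varphi_\epsilon}(w),
\]
with $C$ independent of $\epsilon$. Lemma A gives solutions of
$\db v_\epsilon=\db(\kappa\alpha_0)$ with
$\|v_\epsilon\|^2_{\varphi_\epsilon}\le C$.

The weights decrease as $\epsilon$ decreases. Passing to a weak limit
and using monotone convergence, we get a solution $v$ with
$\int|v|^2e^{-Tb-\psi_0}\le C$. Near $\widehat F$, the form $v$ is
holomorphic and $e^{-\psi_0}=|g|^{-2k}$. This forces $v$ to vanish along
$\widehat F$. Thus $\alpha=\kappa\alpha_0-v$ is a nonzero holomorphic
$n$-form with $\|\alpha\|_{Tb}<\infty$, and Proposition \ref{untwist}
applies.
\end{proof}

\section{Harmonic maps and Busemann potentials}

In this section we construct the data needed in Theorem \ref{extension}.
Let $\sigma:\pi_1X\to G$ be as in Lemma \ref{normal}, with $G\ne1$. Let
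$\g$ be the Lie algebra of $G$, and let $G/K$ be its symmetric space.

By Corlette's theorem \cite{Co}, there is a $\sigma$-equivariant harmonic
map $h:M\to G/K$. By Sampson's theorem \cite{Sa} it is pluriharmonic,
hence real analytic. Let $\vartheta_x$ be the Cartan involution of $\g$
at $h(x)$, and let $\p_x\cong T_{h(x)}(G/K)$ be its $(-1)$-eigenspace. The
trivial connection on $M\times\g$ is $\nabla+\ad(dh)$, where $\nabla$
commutes with $\vartheta$ and is the Levi-Civita connection on the spaces
$\p_x$. Sampson's theorem says moreover that $\nabla^{0,1}$ makes the
spaces $\p_x\otimes\C$ into a holomorphic bundle $E$ on $X$, that
\[
\theta=\partial h:T_X\to E
\]
is holomorphic, and that $U_x=\theta(T_xM)$ is an abelian subspace of
$\g\otimes\C$. Let $k$ be the generic rank of $\theta$. Since $h$ is not
constant, $k\ge1$.

\subsection{The fibres of the harmonic map}
The next proposition is a local form of Mok's factorization theorem
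\cite{Mo}. We include a proof of the statement that we need.

\begin{prop}\label{tube}
There is a tube $(U,g)$ of codimension $k$ in $X$ such that $\sigma$ is
trivial on $\pi_1U$, and $\ker\theta=\ker dg$ on $U$. In particular, $h$
factors through $g$ on each component $\widehat U\subset M$.
\end{prop}

\begin{proof}
We first show that there is no nonempty open set on which $U_x$ always
contains a nonzero real vector. Otherwise, on a smaller connected open
set, there is a smooth $(1,0)$ vector field $v$ such that $H=\theta(v)$
is real and nowhere zero. The form $\nabla^{0,1}H=\theta(\db v)$ takes
values in $U_x$, so it commutes with $H$. By conjugation, so does
$\nabla^{1,0}H$. Also $dh=\theta+\bar\theta$ commutes with $H$. Viewing
$H$ as a function with values in $\g$, we get $[H,dH]=0$.

The operator $\ad H$ is diagonalizable over $\R$. After shrinking the
open set, we can write $\ad H=\sum\lambda_iP_i$ with distinct eigenvalues
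and smooth eigenprojections. The equation $[H,dH]=0$ gives
$P_j(dP_i)P_i=0$ for $i\ne j$. So the eigenspaces are constant, and in
particular the centralizer $\mathfrak l$ of $H(x)$ does not depend on $x$.
As $\vartheta_xH(x)=-H(x)$, we have $\vartheta_x\mathfrak l=\mathfrak l$
on our open set, and then on all of $M$ by analyticity. Fix $x$.
Equivariance and Zariski density now show that
$\Ad(a)\vartheta_x\Ad(a)^{-1}$ preserves $\mathfrak l$ for every $a\in G$.
Taking $a\in\exp\p_x$ and composing with $\vartheta_x$, we find that
$[\p_x,\mathfrak l]\subset\mathfrak l$. Since $G$ has no compact factors,
$\p_x$ generates $\g$. Thus $\mathfrak l$ is an ideal of $\g$ with nonzero
centre, which is impossible.

If a real tangent vector $v+\bar v$ lies in $\ker dh$, then $\theta(iv)$
is real. It follows that $\ker dh=\ker\theta$ at some point where
$\theta$ has rank $k$. Since $\ker\theta\subset\ker dh$ everywhere, the
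maximal real rank of $dh$ is $2k$, and the two kernels agree wherever
this rank is attained.

The image of $\sigma$ is discrete and torsion free, so $h$ descends to a
smooth map $\bar h$ from $X$ to the manifold
$\sigma(\pi_1X)\backslash G/K$. The image of the set where $d\bar h$ has
rank less than $2k$ has zero $2k$-dimensional Hausdorff measure
\cite[3.4.3]{Fe}. Hence there is a connected component $F$ of a fibre of
$\bar h$ along which the rank is $2k$. It is a compact leaf of the
holomorphic foliation $\ker\theta$, which is regular near $F$. Its
holonomy is trivial, because $\bar h$ is constant on leaves and injective
on small transversals. By Reeb stability, $F$ is the central fibre of a
tube $U$ whose fibres are leaves. Finally, $\sigma$ is trivial on
$\pi_1U=\pi_1F$, since $\bar h(F)$ is a point.
\end{proof}

\subsection{The Levi form of a Busemann function}
Let $\Xi=G/P$ be the orbit of a regular point at infinity of $G/K$. Here
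$P$ is a minimal parabolic subgroup, and $\Xi$ is compact. We recall the
following facts, cf.\ \cite{Eb}. The Busemann function $\beta_\xi$ of
$\xi\in\Xi$ is smooth and convex, with gradient of norm one. The kernel
of its Hessian at a point $y$ is the tangent space to the unique maximal
flat through $y$ which is asymptotic to $\xi$. For $y=h(x)$ we denote this
kernel by $\aaa_{\xi,x}\subset\p_x$. It is a maximal abelian subspace,
contained in the Lie algebra $\mathfrak q_\xi$ of the stabilizer of $\xi$.

Put $b_\xi=\beta_\xi\circ h$. This function satisfies (P1). Since $h$ is
pluriharmonic,
\[
\lev_{b_\xi}(v)=\operatorname{Hess}\beta_\xi\big(\theta(v),\overline{\theta(v)}\big)\ge0,
\]
with equality at $x$ if and only if $\theta(v)\in\aaa_{\xi,x}\otimes\C$.

\begin{lemma}\label{transverse}
For every $x\in M$ and $\xi\in\Xi$, there is a $\gamma\in\pi_1X$ such that
\[
U_{\gamma x}\cap(\aaa_{\xi,\gamma x}\otimes\C)=0 .
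\]
\end{lemma}

\begin{proof}
Consider the elements $u\in U_x$ with $[u,\bar u]=0$. For the Hermitian
form defined by $\vartheta_x$, the adjoint of $\ad u$ is $\ad\bar u$. The
operators $\ad u$ are therefore commuting normal operators, and they
commute with each other's adjoints. Hence the real and imaginary parts of
all these $u$ lie in a single maximal abelian subspace
$\aaa\subset\p_x$.

Suppose that $0\ne u\in U_x\cap(\aaa_{\zeta,x}\otimes\C)$ for some
$\zeta\in\Xi$. Then $[u,\bar u]=0$, so the real and imaginary parts of
$u$ lie in $\aaa\cap\aaa_{\zeta,x}$. Thus $\zeta$ belongs to
\[
\Xi_0=\{\zeta\in\Xi:\ \aaa\cap\mathfrak q_\zeta\ne0\}.
\]
This is the Zariski closed set on which $\exp\aaa$ fails to act locally
freely. It is not all of $\Xi$. Indeed, the open Bruhat cell is
equivariantly isomorphic to the sum of the negative root spaces of
$\aaa$, and the action is free at a vector whose root components are all
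nonzero. By Zariski density, there is a $\gamma$ with
$\sigma(\gamma)^{-1}\xi\notin\Xi_0$. The lemma follows by equivariance.
\end{proof}

\begin{prop}\label{potential}
There are a horizontal potential $b$ for $\theta$, a tube $(U,g)$ as in
Proposition \ref{tube}, and a component $\widehat U\subset M$ on which
$b=b_0\circ g$ with $b_0$ strictly plurisubharmonic. If $X$ is of general
type, the central fibre can be taken to be of general type or a point.
\end{prop}

\begin{proof}
Fix $x_0\in M$ lying over the tube of Proposition \ref{tube}. Then
$\theta$ has constant rank near the orbit of $x_0$. By Lemma
\ref{transverse}, for each $\xi$ there is a $\gamma$ such that
$\lev_{b_\xi}$ is positive definite on $T_M/\ker\theta$ at $\gamma x_0$.
This condition is open in $\xi$ and in the point. Since $\Xi$ is compact,
there are a finite set $S\subset\pi_1X$ and constants $c,r>0$ such that,
for every $\xi$, the inequality $\lev_{b_\xi}\ge c|\theta|^2$ holds on the
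ball $B(\gamma x_0,r)$ for some $\gamma\in S$.

Now fix $\xi$ and put $b=b_\xi$. For $\delta\in\pi_1X$, the function
$b\circ\delta$ differs from $b_{\sigma(\delta)^{-1}\xi}$ by a constant.
So $\lev_b\ge c|\theta|^2$ on $B(\delta\gamma x_0,r)$ for some
$\gamma\in S$. As $X$ is compact, this proves (P2).

On the component $\widehat U$ through the centre of such a ball, we have
$b=b_0\circ g$, and $b_0$ is strictly plurisubharmonic on a nonempty open
set. We replace $\D^k$ by a small polydisc centred at a general point of
this set. A general fibre $F$ of $g$ has trivial normal bundle, so
$K_F=K_X|_F$. If $K_X$ is big, then a multiple of it is the sum of an
ample divisor and an effective one. The latter does not contain a general
fibre, so $K_F$ is big.
\end{proof}

\section{Vanishing below the top degree}

In order to use \eqref{atiyah} on a fibre, we must show that only the
top degree contributes. Throughout this section, $\rho$ is large with
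solvable-by-discrete image, and $\sigma$ is as in Lemma \ref{normal}.

\subsection{Two reductions}
The first is the linear growth argument of \cite{JZ} and \cite{CX}.

\begin{lemma}\label{linear}
Let $Y\subset X$ be a smooth closed subvariety, and let $a$ be a
holomorphic one-form on $Y$ which is exact on $\widehat Y$. Then
$a\wedge\beta=0$ for all $\beta\in\HH^p(\widehat Y)$.
\end{lemma}

\begin{proof}
Write $a=df$, where $f$ has at most linear growth. Let $\kappa_R$ be a
cutoff function which equals $1$ on $B(o,R)$, is supported in $B(o,2R)$,
and satisfies $|d\kappa_R|\le C/R$. The forms
\[
d(\kappa_Rf\beta)=\kappa_R\,a\wedge\beta+f\,d\kappa_R\wedge\beta
\]
converge in $L^2$ to $a\wedge\beta$. But $a\wedge\beta$ lies in
$\HH^{p+1}(\widehat Y)$, so it is coclosed and orthogonal to all of them.
\end{proof}

\begin{lemma}\label{fubini}
Let $(U,g)$ be a tube of codimension $r\ge0$ in a smooth closed
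subvariety $Y\subset X$. Let $0\ne\beta\in\HH^p(\widehat Y)$ satisfy
$dg_j\wedge\beta=0$ on a component $\widehat U\subset\widehat Y$, for all
$j$. Then $p\ge r$, and $\HH^{p-r}(\widehat Z)\ne0$ for some fibre $Z$ of
$g$.
\end{lemma}

\begin{proof}
On $\widehat U$ we have $\beta=dg_1\wedge\dots\wedge dg_r\wedge\beta'$,
for a unique holomorphic $(p-r)$-form $\beta'$ along the fibres. It is
not identically zero. Over a smaller polydisc, the pointwise norms of
$\beta$ and $\beta'$ are comparable. By Fubini's theorem, $\beta'$ is
square integrable and nonzero on almost every fibre.
\end{proof}

\subsection{The unipotent part}
We recall some facts from \cite[\S\S1--2]{Si}. A semisimple flat bundle
$(V,D)$ on $X$ has a harmonic metric. It gives a decomposition $D=D'+D''$,
where $D'=\partial_V+\phi^*$, $D''=\db_V+\phi$, and $\phi$ is the Higgs
field. These operators have square zero and anticommute. Harmonic forms
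are those killed by both, and $\ker D'$ is the sum of the harmonic forms
and the image of $D'$. A form which is $D'$-exact and $D$-closed lies in
the image of $D'D''=D'D$. If $V$ is trivial on a smooth projective variety
$Z\to X$, then the harmonic metric is parallel on $Z$, and there
$D'=\partial$ and $D''=\db$.

The following consequence of formality is of the kind used in
\cite{EKPR}.

\begin{lemma}\label{unipotent}
Let $\tau$ be a linear representation of $\pi_1X$ with semisimplification
$V$. Let $C\to X$ be a smooth compact curve on which $V$ is trivial. If
the restriction map $H^1(X,\End V)\to H^1(C,\End V)$ is zero, then $\tau$
is trivial on $\pi_1C$.
\end{lemma}

\begin{proof}
Split a Jordan--H\"older filtration of $\tau$ smoothly. Its flat
connection becomes $D+\sum_{j\ge1}\eta_j$. Here $\eta_j$ is a one-form with
values in the flat summand $\mathfrak n_j\subset\End V$ which lowers the
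grading by $j$, and
\begin{equation}\label{MC}
D\eta_j=-\sum_{0<i<j}\eta_i\wedge\eta_{j-i}.
\end{equation}
We may assume that $D'\eta_j=0$ for all $j$. Indeed, suppose that this
holds for smaller indices. Since $D'$ is a derivation, \eqref{MC} shows
that $D'\eta_j$ is $D$-closed. So $D'\eta_j=D'Df$ for a section $f$ of
$\mathfrak n_j$. The gauge transformation $1-f$ replaces $\eta_j$ by
$\eta_j-Df$ and leaves the earlier terms unchanged.

Write $\eta_j=\alpha_j+D'f_j$ with $\alpha_j$ harmonic. On $C$, the form
$\alpha_j$ is killed by $\partial$ and $\db$, and it is exact by
hypothesis. Hence it vanishes there, and $\eta_j|_C=\partial f_j$. If
$\eta_i|_C=0$ for all $i<j$, then \eqref{MC} gives $\db\partial f_j=0$ on
$C$. So $f_j$ is constant on $C$ and $\eta_j|_C=0$. The lemma follows by
induction.
\end{proof}

\begin{lemma}\label{span}
Let $Z\subset X$ be a smooth closed subvariety on which $\rho^{ss}$ is
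trivial. Then the holomorphic one-forms on $Z$ which are exact on
$\widehat Z$ span the cotangent space at a general point of $Z$.
\end{lemma}

\begin{proof}
Let $V$ run over the semisimple representations of $\pi_1X$ which are
trivial on $\pi_1Z$. Let $\mathbf H\subset H^1(Z,\C)$ be the span of the
images of the maps
\[
H^1(X,V)\otimes V^*\longrightarrow H^1(Z,\C).
\]
Every class in $\mathbf H$ vanishes on the kernel of
$\pi_1Z\to\pi_1X$, so it is exact on $\widehat Z$. The space $\mathbf H$
is stable under the field automorphisms of $\C$, so it is defined over
$\Q$.

It is also stable under the Hodge decomposition. To see this, let
$\alpha=\alpha^{1,0}+\alpha^{0,1}$ be a harmonic one-form with values in
$V$. Let $V_-$ be the semisimple flat bundle obtained by replacing $\phi$
with $-\phi$. It coincides with $V$ on $Z$. Separating types in the
equations $D'\alpha=D''\alpha=0$, one sees that
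$\alpha^{1,0}-\alpha^{0,1}$ is harmonic for $V_-$. Thus the components of
$\alpha^{1,0}|_Z$ and $\alpha^{0,1}|_Z$ have classes in $\mathbf H$.

Consequently, there is a map $f$ from $Z$ to an abelian variety $A$ with
$f^*H^1(A,\C)=\mathbf H$. If $f$ contracted a curve, then $\rho$ would be
trivial on its normalization, by Lemma \ref{unipotent}. As $\rho$ is
large, $f$ is finite. In particular, it is an immersion at a general
point.
\end{proof}

\subsection{The vanishing theorem}

\begin{prop}\label{vanish}
Let $Y\subset X$ be a smooth closed subvariety. Suppose either that
$\sigma$ is trivial on $\pi_1Y$, or that $Y=X$. Then
$\HH^p(\widehat Y)=0$ for $p<\dim Y$, and therefore
\[
\chi(Y,K_Y)=\dim_\Lambda\HH^{\dim Y}(\widehat Y).
\]
\end{prop}

The case $Y=X$ is contained in the theorem of Deng and Wang \cite{DW}.

\begin{proof}
Let $0\ne\beta\in\HH^p(\widehat Y)$, with $p<m=\dim Y$. Suppose first
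that $\sigma$ is trivial on $\pi_1Y$. Let $r$ be the dimension of the
image of $Y$ in $\Alb X$. Over a small polydisc around a general point of
this image, the map gives a tube $(U,g)$ in $Y$ of codimension $r$. The
forms $dg_j$ are combinations, with holomorphic coefficients, of
restrictions of holomorphic one-forms on $X$. The latter are exact on
$M$. By Lemmas \ref{linear} and \ref{fubini}, there are a fibre $Z$ and a
nonzero form $\beta'\in\HH^{p-r}(\widehat Z)$. By Lemma \ref{normal}(2),
$\rho^{ss}$ is trivial on $Z$. Lemmas \ref{span} and \ref{linear} then
show that, at a general point, $a\wedge\beta'=0$ for every $(1,0)$
covector $a$. Since $p-r<m-r=\dim Z$, this forces $\beta'=0$, a
contradiction.

Now let $Y=X$ and $G\ne1$. Take $b$ and $\widehat U$ from Proposition
\ref{potential}, and $\kappa_R$ as in Lemma \ref{linear}. The form $\beta$
is closed and $db$ is bounded, so Stokes' theorem gives
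\[
0\le\int_M\kappa_R\;i\partial\db b\wedge i^{p^2}\beta\wedge\bar\beta
\wedge\omega^{n-p-1}\le\frac CR\|\beta\|^2 .
\]
Letting $R\to\infty$, we see that the nonnegative integrand vanishes. As
$b_0$ is strictly plurisubharmonic, $dg_j\wedge\beta=0$ on $\widehat U$
for all $j$. By Lemma \ref{fubini}, $\HH^{p-k}(\widehat Z)\ne0$ for some
fibre $Z$ of $g$. This contradicts the first case, because $\sigma$ is
trivial on $\pi_1Z$.

The last assertion follows from \eqref{atiyah}.
\end{proof}

\section{Positivity of the holomorphic Euler characteristic}

\subsection{Varieties finite over an abelian variety}
The induction starts from the following case. Its proof combines four
known results, which we state for a smooth projective variety $X$ of
dimension $n\ge1$ with a finite map $f$ to an abelian variety $A$.
\begin{itemize}
\item[(i)] There is an isogeny $\varphi:A'\to A$ such that
$\varphi^*f_*K_X$ is globally generated \cite{CJ}, \cite{LPS}.
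\item[(ii)] One has $H^i(X,P)=0$ for $i<n$ and general
$P\in\operatorname{Pic}^0X$ \cite{GL1}.
\item[(iii)] Let $v\in H^1(X,\mathcal O_X)$. For small $t\ne0$, the space
$H^i(X,\exp(tv))$ has the same dimension as the $i$th cohomology of the
complex $(H^\bullet(X,\mathcal O_X),\,v\cup\cdot\,)$ \cite[Cor.~3.3]{GL2}.
\item[(iv)] If $X$ is of general type, every holomorphic one-form on $X$
has a zero \cite{PS}.
\end{itemize}
The use of (iii) below goes back to \cite{EL}.

\begin{prop}\label{abelian}
If a smooth projective variety $X$ of general type admits a finite map to
an abelian variety, then $\chi(X,K_X)>0$.
\end{prop}

\begin{proof}
Since $f$ is finite, $f^*f_*K_X\to K_X$ is surjective. By (i), after
passing to a finite \'etale cover we may assume that $K_X$ is globally
generated. Suppose that $\chi(X,K_X)\le0$. By (ii), $H^n(X,P)=0$ for $P$
outside a proper closed analytic subset of $\operatorname{Pic}^0X$. Choose
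$v$ with $\exp(v)$ outside this subset. Then $H^n(X,\exp(tv))=0$ for all
small $t\ne0$. By (iii), cup product with $v$ maps
$H^{n-1}(X,\mathcal O_X)$ onto $H^n(X,\mathcal O_X)$. Conjugating, we get a
holomorphic one-form $a$ such that
\[
H^0(X,K_X)=a\wedge H^0(X,\Omega_X^{n-1}).
\]
As $K_X$ is globally generated, $a$ has no zeros. This contradicts (iv).
\end{proof}

\subsection{The main theorem}
We need one further result, due to Delzant \cite{De}. If the fundamental
group of a compact K\"ahler manifold has a solvable quotient which is not
virtually nilpotent, then a finite \'etale cover of the manifold maps
holomorphically onto a curve of genus at least two.

\begin{thm}[Koll\'ar's conjecture for discrete monodromy]\label{main}
Let $X$ be a smooth projective variety of dimension $n$ with a large
linear representation $\rho$ whose image is solvable-by-discrete. Then
\[
X\text{ is of general type}\iff\chi(X,K_X)>0\iff\HH^n(M)\ne0 .
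\]
\end{thm}

\begin{proof}
The second equivalence follows from Proposition \ref{vanish}. If $\pi_1X$
is generically large and $\HH^n(M)\ne0$, then $X$ is of general type, by
the Poincar\'e series argument of Gromov and Koll\'ar
\cite[Ch.~13]{Ko}, cf.\ also \cite{DW}.

It remains to prove that $\chi(X,K_X)>0$ when $X$ is of general type. We
argue by induction on $n$, a point having $\chi=1$. We pass to finite
\'etale covers freely, and distinguish three cases.

{\em Case 1: $\rho(\pi_1X)$ is not virtually solvable.} Then $G\ne1$ in
Lemma \ref{normal}. Take $b$ and the tube $U$ from Proposition
\ref{potential}. The central fibre $F$ has dimension $n-k<n$, and it is
of general type or a point. The restriction of $\rho$ to $\pi_1F$ is
large, with solvable-by-discrete image. By induction, $\chi(F,K_F)>0$.
Since $\sigma$ is trivial on $\pi_1F$, Proposition \ref{vanish} gives
$\HH^{n-k}(\widehat F)\ne0$. By Theorem \ref{extension},
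$\HH^n(M)\ne0$. Hence $\chi(X,K_X)>0$.

{\em Case 2: $\rho(\pi_1X)$ is virtually solvable but not virtually
nilpotent.} By Delzant's theorem, we may assume that $X$ maps onto a curve
of genus at least two. The image of $\pi_1X$ has finite index in the
fundamental group of the curve. Uniformization therefore gives a linear
representation $\tau$ of $\pi_1X$ whose image is discrete and not
virtually solvable. The representation $\rho\oplus\tau$ is large, and its
image is solvable-by-discrete and not virtually solvable. So Case 1
applies to it.

{\em Case 3: $\rho(\pi_1X)$ is virtually nilpotent.} We may assume that
its Zariski closure is connected and nilpotent, hence the product of a
torus and a unipotent group. Write $\rho=(\rho_s,\rho_u)$ accordingly. We
may also assume that the image of $\rho_s$ is torsion free. Suppose that
the Albanese map of $X$ contracts a curve, with normalization $C$. Then
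$H^1(X,\C)\to H^1(C,\C)$ is zero. So $\rho_s$ is trivial on $\pi_1C$, and
by Lemma \ref{unipotent} so is $\rho_u$. This is impossible, since $\rho$
is large. Thus the Albanese map is finite, and Proposition \ref{abelian}
completes the proof.
\end{proof}

\subsection{Consequences}

\begin{cor}[Aspherical varieties]
Let $X$ be an aspherical smooth projective variety whose fundamental
group is isomorphic to a discrete subgroup of $\GL_N(\C)$. Then
$\chi(X,K_X)$ is positive if $X$ is of general type, and zero otherwise.
\end{cor}

\begin{proof}
The given embedding is a large representation. Apply Theorem \ref{main}
and Proposition \ref{vanish}.
\end{proof}

\begin{cor}
Let $\mathcal A$ be the total space of the universal family of
principally polarized abelian varieties of dimension $d$ with level
$\ell\ge3$ structure. Every smooth projective variety $X$ of general type
with a finite map to $\mathcal A$ satisfies $\chi(X,K_X)>0$.
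\end{cor}

\begin{proof}
The group $\pi_1\mathcal A$ lies in
$\Z^{2d}\rtimes\operatorname{Sp}_{2d}(\Z)\subset\GL_{2d+1}(\Z)$. The
universal cover of $\mathcal A$ is the product of $\C^d$ and the Siegel
upper half space, which contains no compact curve. So the induced
representation of $\pi_1X$ is large.
\end{proof}

\begin{cor}[Growth of the geometric genus]
Let $X$ be as in Theorem \ref{main}. Let $X_i\to X$ be a tower of finite
Galois \'etale covers of degrees $d_i$, with $\bigcap_i\pi_1X_i=1$. Then
$p_g(X_i)/d_i$ converges, and the limit is positive if and only if $X$ is
of general type.
\end{cor}

\begin{proof}
Kazhdan's inequality \cite{Ka}, cf.\ \cite[\S4]{YY}, bounds
$\limsup h^{p,0}(X_i)/d_i$ by the von Neumann dimension of $\HH^p(M)$.
This dimension is zero for $p<n$. Since
$\chi(X_i,K_{X_i})=d_i\,\chi(X,K_X)$, the ratio $p_g(X_i)/d_i$ tends to
$\chi(X,K_X)$.
\end{proof}

\begin{rems}
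(1) One cannot replace ``large'' by ``generically large'' in Theorem
\ref{main}. The threefold of \cite{EL} has maximal Albanese dimension, so
it has a generically large representation with discrete abelian image. In
Proposition \ref{abelian}, it is the surjectivity of $f^*f_*K_X\to K_X$
that fails for this example.

(2) Discreteness is used only in Proposition \ref{tube}, to make the
leaves of $\ker\theta$ compact. Linearity is used to construct the
potential $b$ and to describe the fibres. Theorem \ref{extension} itself
makes no assumption on $\pi_1X$.
\end{rems}

\section*{Appendix}

We prove here the two analytic lemmas used in section 2. The first is the
usual duality argument of H\"ormander and Andreotti--Vesentini, cf.\
\cite[Ch.~VIII]{Dem}.

\begin{lemma*}[A]
Let $\varphi$ be a smooth real function on $M$, and let $f$ be a
$\db$-closed $(n,1)$-form with $\|f\|_\varphi<\infty$. Suppose that
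$|\langle f,w\rangle_\varphi|^2\le A\,Q_\varphi(w)$ for all smooth
compactly supported $w$. Then there is an $(n,0)$-form $v$ with
$\db v=f$ and $\|v\|^2_\varphi\le A$.
\end{lemma*}

\begin{proof}
Since $M$ is complete, smooth compactly supported forms are dense in
$\operatorname{Dom}\db\cap\operatorname{Dom}\db^*_\varphi$ for the graph
norm. So the inequality holds on this space. Let
$w\in\operatorname{Dom}\db_\varphi^*$, and let $w_1$ be its orthogonal
projection to $\ker\db$. Then $\db^*_\varphi w_1=\db^*_\varphi w$, and
\[
|\langle f,w\rangle_\varphi|^2=|\langle f,w_1\rangle_\varphi|^2
\le A\|\db^*_\varphi w\|^2_\varphi .
\]
The Hahn--Banach and Riesz theorems give a form $v$ with
$\|v\|_\varphi^2\le A$ and
$\langle v,\db^*_\varphi w\rangle_\varphi=\langle f,w\rangle_\varphi$ for
all such $w$.
\end{proof}

The second is a sampling inequality of Logvinenko--Sereda type.

\begin{lemma*}[B]
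Let $E'$ be a Hermitian holomorphic bundle on $X$, let $b$ be a Lipschitz
function on $M$, and let $T>0$. Let $\Omega\subset M$ be an open set such
that every ball of radius $R$ contains a ball of radius $r\le R$ which
lies in $\Omega$. Then there is a constant $C$ such that
\[
\|v\|_{sb}^2\le C\Big(\|\db v\|_{sb}^2+\int_\Omega|v|^2e^{-sb}\Big)
\]
for all $0\le s\le T$ and all smooth compactly supported sections $v$ of
$E'$ over $M$.
\end{lemma*}

\begin{proof}
We claim that for every $\epsilon>0$ there is a $C_\epsilon$ such that,
whenever $B(y,r)\subset B(x,R)$,
\begin{equation}\label{local}
\int_{B(x,R)}|v|^2\le\epsilon\int_{B(x,2R)}|v|^2
+C_\epsilon\Big(\int_{B(x,2R)}|\db v|^2+\int_{B(y,r)}|v|^2\Big).
\end{equation}
Otherwise there are $x_j,y_j,v_j$ with $\int_{B(x_j,2R)}|v_j|^2=1$ and
$\int_{B(x_j,R)}|v_j|^2\ge\epsilon$, for which the last bracket tends to
zero. Applying deck transformations and passing to a subsequence, we may
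assume that $x_j\to x$ and $y_j\to y$. By the interior elliptic estimate
for $\db$ and Rellich's lemma, a subsequence of $v_j$ converges in
$L^2(B(x,3R/2))$ to a holomorphic section. The limit vanishes near $y$,
hence on the whole ball. This contradicts the lower bound $\epsilon$, and
proves \eqref{local}.

In \eqref{local} we may replace $B(y,r)$ by $\Omega\cap B(x,2R)$. We then
multiply by $e^{-sb(x)}$ and integrate over $x\in M$. On a ball of radius
$2R$, the weight $e^{-sb}$ varies by a factor which is bounded for
$0\le s\le T$. The volumes of balls of a fixed radius are bounded above
and below. By Fubini's theorem,
\[
c_1\|v\|^2_{sb}\le c_2\,\epsilon\,\|v\|_{sb}^2
+c_2C_\epsilon\Big(\|\db v\|_{sb}^2+\int_\Omega|v|^2e^{-sb}\Big),
\]
where $c_1,c_2>0$ do not depend on $s$ or $\epsilon$. Taking
$\epsilon=c_1/(2c_2)$ proves the lemma.
\end{proof}

\end{document}
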